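# Ergodic negative-energy levels of the Newtonian $N$-centre problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the planar Newtonian $N$-centre problem can be ergodic on an entire compact energy surface. If the mass distribution of the centres is weakly close to the uniform distribution on a disc or a circle, there is a negative energy at which the flow has non-zero Lyapunov exponents almost everywhere and is Bernoulli for the Liouville measure. This covers regular $N$-gons of equal masses for all large $N$, and all but an exponentially small proportion of the configurations of $N$ equal masses in a disc. The energy is the one at which a stable orbit encircling the centres disappears. At almost every slightly larger energy the flow is not ergodic.

## 1. Introduction

The planar $N$-centre problem is
$$\ddot x=\nabla V_\mu(x),\qquad V_\mu(x)=\int\frac{d\mu(c)}{|x-c|},\qquad \mu=\sum_{j=1}^N m_j\delta_{c_j},\quad m_j>0 .$$
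We write $\Sigma(\mu,h)$ for the energy surface $\frac12|\dot x|^2-V_\mu=h$, with collision orbits continued by reflection. These orbits have measure zero, so the ergodic properties below do not depend on that convention.

### Previous results

The problem is integrable for $N\le2$. For $N\ge3$ and $h>0$, Bolotin [Bo] proved analytic non-integrability. At positive energy there are chaotic invariant sets under very general assumptions [KK, BK, BC], but in the Newtonian problem the bounded orbits have measure zero [KK].

For $h<0$ all orbits are bounded, and much less is known. Bolotin and Negrini [BN] and Dimare [Di] found chaotic sets in perturbations of the two-centre problem. Soave and Terracini [ST] constructed symbolic dynamics for arbitrary configurations when $|h|$ is small. This was extended to anisotropic potentials in [BCT]. These results give no information about a typical orbit. To my knowledge, no Newtonian $N$-centre problem was known to have positive Lyapunov exponents on a set of positive Liouville measure.

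Ergodicity is known for some related systems: Coulombic periodic potentials at high energy [Kn], potentials of finite range on the torus [DL], and specially constructed metrics on the sphere [Do, BG2]. For a given smooth system, even positivity of the metric entropy is usually hard to prove. For the standard map it was obtained only in 2026 [OA, Sl].

### New results

Call a rotation-invariant probability measure $\sigma$ **round** if it is one of the following:

- the uniform measure on the unit circle;
- a measure carried by an annulus or disc $\{r_-\le|c|\le1\}$, $0\le r_-<1$, with an area density bounded below there by a positive constant.

In the field of $\sigma$, the energy of the circular orbit of radius $r>1$ has a unique minimum $h_*\in(-\frac12,0)$, attained at a radius $r_0>1$ (Lemma 3). This is the innermost stable circular orbit outside the mass.

Fix $R\in(1,r_0)$. Let $\mathcal M$ be the space of finite positive measures on $\{|c|\le R\}$, with the weak topology.

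**Theorem 1.** *Let $\sigma$ be round. There are an open neighbourhood $\mathcal N$ of $\sigma$ in $\mathcal M$ and a continuous function $h:\mathcal N\to(-\frac12,0)$, with $h(\sigma)=h_*$, such that the following holds for every finitely supported $\mu\in\mathcal N$.*

*(a) The surface $\Sigma(\mu,h(\mu))$ is compact. The flow on it, in Newtonian time, is Bernoulli with respect to normalized Liouville measure. In particular it is ergodic and mixing. It has a positive Lyapunov exponent almost everywhere and positive metric entropy.*

*(b) Some collision orbit is dense in $\Sigma(\mu,h(\mu))$.*

*(c) There is $\delta>0$ such that, for almost every $h\in(h(\mu),h(\mu)+\delta)$, the flow on $\Sigma(\mu,h)$ has a stable periodic orbit and is not ergodic.*

No symmetry of the configuration is required, and there is no lower bound on the masses or on the distances between centres.

**Corollary 2.** *(i) For every large $N$, the conclusions hold for masses $1/N$ at the vertices of the regular $N$-gon inscribed in the unit circle, and for all sufficiently close masses and positions.*

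*(ii) Place $N$ masses $1/N$ independently and uniformly in the unit disc. The conclusions hold with probability at least $1-Ce^{-cN}$, where $C,c>0$ are absolute constants.*

*Proof.* The measures in (i) converge to the uniform measure on the circle. For (ii), $\mathcal N$ contains a neighbourhood defined by finitely many continuous test functions. Apply Hoeffding's inequality to each of them. ∎

For total mass $M$ and radius $\ell$, the energy is multiplied by $M/\ell$. It does not tend to zero as $N\to\infty$. The theorem gives one ergodic energy for each configuration, and by (c) ergodicity fails on every open interval around that energy. The theorem gives no explicit lower threshold for $N$, and it does not decide whether the metric entropy is positive at other energies.

### Method

The motion is a reparametrized geodesic flow of the Jacobi metric. When $h<0$, this metric has positive curvature near the boundary of the Hill region $\{V_\mu+h\ge0\}$. The proof rests on three facts.

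1. The sign of the curvature is governed by a weighted variance of the centres, which is lower semicontinuous in $\mu$. Negative curvature therefore survives when a continuous mass is replaced by point masses (§3).
2. For $\sigma$ at energy $h_*$, the curvature is negative for $r<r_0$, and the rest of the Hill region acts as a focusing cap (§§3, 6).
3. Focusing survives the loss of rotational symmetry under one scalar condition: the orbit bounding the cap must remain parabolic. We choose the energy to meet this condition (§§4–6).

Focusing caps come from Donnay [Do] and Burns–Gerber [BG2]; see also [DL]. The passage from invariant cones to ergodicity in §7 follows ideas of Wojtkowski [Wo], Burns–Gerber [BG1] and Katok–Burns [KB].

Throughout, $(r,\theta)$ are polar coordinates, $s=\log r$, and $L=x\wedge\dot x$ is the angular momentum. If $\mu\to\sigma$, then $V_\mu\to V_\sigma$ with all derivatives on compact subsets of $\{r>R\}$. We shrink $\mathcal N$ finitely many times.

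## 2. Regularization and Jacobi fields

Let $\mu$ be finitely supported, put $V=V_\mu$, and let $h<0$ be a regular value of $-V$. Near $c_j$ write $V=m_j/|x-c_j|+V_j$ and use the Levi-Civita variables $x=c_j+w^2$, $\zeta=2\bar w\dot x$. The energy relation becomes
$$|\zeta|^2=8\big(m_j+|w|^2(V_j+h)\big).\tag{2.1}$$
Adding the circles $w=0$ and identifying $(w,\zeta)$ with $(-w,-\zeta)$ makes $\Sigma=\Sigma(\mu,h)$ a compact smooth three-manifold.

**A smooth model of Newtonian time.** Let $\chi$ equal $|x-c_j|$ near each $c_j$, and be smooth and positive elsewhere. Multiplying the Newtonian vector field by $\chi$ gives a smooth non-vanishing field $X_0$ on $\Sigma$. Its flow $\psi_\tau$ preserves a smooth volume. Put
$$\bar\chi=\int_0^1\chi\circ\psi_\tau\,d\tau>0,\qquad k=\int_0^1(1-\tau)\,\chi\circ\psi_\tau\,d\tau .$$
Then $\bar\chi-\chi=X_0k$.

Let $\varphi_t$ be the flow of $X=X_0/\bar\chi$. Along an orbit segment, $\varphi$-time exceeds Newtonian time by the increment of $k$. Hence $z\mapsto\varphi_{-k(z)}(z)$ is a homeomorphism conjugating the Newtonian flow to $\varphi$. It takes Liouville measure to the smooth invariant volume of $\varphi$, because each is locally the product of the transverse symplectic area and time. We may therefore work with the smooth flow $\varphi$.

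Let $E=T\Sigma/\mathbb RX$, with a fixed continuous norm. For $v\in E$ we write $v(t)$ for its image under the linearized flow. The map on $E$ induced by an orbit segment does not depend on the time parametrization.

**Jacobi coordinates.** Over the interior of the Hill region, orbits are geodesics of
$$g=2(V+h)|dx|^2 .$$
Near a centre, $g$ lifts to a smooth metric, equal to $|dw|^2$ times the right side of (2.1). Let $K$ be the curvature. The normal component $J$ of a Jacobi field and its arclength derivative $J'$ are smooth coordinates on $E$, including over the centres. The invariant area is $dJ\wedge dJ'$. Since $J''=-KJ$, the quadratic form $Q=JJ'$ satisfies
$$Q'=J'^2-KJ^2.\tag{2.2}$$

Call a $2\times2$ matrix **one-signed** if its entries are all positive or all negative. Products of one-signed matrices are one-signed. If a linear system $v'=A(t)v$ has positive off-diagonal coefficients in the interior of an interval, its transition matrix over that interval has positive entries. This applies to the Jacobi equation when $K<0$.

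If $A=\begin{pmatrix}a&b\\c&d\end{pmatrix}$ is one-signed with determinant $1$, then
$$Q(Av)-Q(v)=acJ^2+2bcJJ'+bdJ'^2\quad\text{is positive definite},\tag{2.3}$$
because $ac>0$ and the determinant of this form is $bc>0$.

## 3. Curvature

For non-zero $\mu\in\mathcal M$ define
$$\Phi_\mu(x)=\inf_{y\in\mathbb R^2}\int_{c\ne x}\frac{|y-c|^2}{|x-c|^3}\,d\mu(c).$$
Off the support of $\mu$ we have $\Delta V=\int|x-c|^{-3}d\mu$, and the integral above equals $V+2(x-y)\cdot\nabla V+|x-y|^2\Delta V$. The infimum is attained at a weighted mean of the points of the support. Since $K=-\Delta\log(V+h)/(4(V+h))$, we obtain
$$\Phi_\mu=V-\frac{|\nabla V|^2}{\Delta V},\qquad K=-\frac{\Delta V}{4(V+h)^3}\,(h+\Phi_\mu).\tag{3.1}$$

Now let $\sigma$ be round. The circular orbit of radius $r=e^s>1$ has energy $\mathcal E(s)=-V_\sigma-\frac12\partial_sV_\sigma$.

**Lemma 3.** *(i) $\mathcal E$ has a unique critical point $s_0=\log r_0>0$. It is a non-degenerate minimum, and $h_*=\mathcal E(s_0)\in(-\frac12,0)$.*

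*(ii) The function $F(s)=2r^2(V_\sigma+h_*)$, $s>0$, satisfies*
$$F(s_0)>0,\qquad F'(s_0)=F''(s_0)=0,\qquad F'<0\ \text{ for }s\ne s_0,\qquad F'''<0\ \text{ for }s\ge s_0 .$$

*(iii) $h_*+\Phi_\sigma(x)>0$ whenever $|x|<r_0$.*

*Proof.* Write $V=V_\sigma$, and let primes denote $d/ds$. Parseval's identity for $(1-te^{i\theta})^{-1/2}$ gives, for $0\le t<1$,
$$\frac1{2\pi}\int_0^{2\pi}\frac{d\theta}{|1-te^{i\theta}|}=\sum_{n\ge0}a_nt^{2n},\qquad a_n=16^{-n}\binom{2n}{n}^2.\tag{3.2}$$
Thus for $r>1$,
$$V=\sum_{n\ge0}b_nr^{-2n-1},\qquad b_n=a_n\int|c|^{2n}d\sigma>0,\qquad b_0=1.$$
For $n\ge1$, both $a_n$ and the moment are bounded below by a positive constant times $1/n$. Hence $\sum n^2b_n=\infty$.

(i) We have
$$\mathcal E=\sum_{n\ge0}\big(n-\tfrac12\big)b_nr^{-2n-1},\qquad 2r\,\mathcal E'=1-\sum_{n\ge1}(4n^2-1)b_nr^{-2n}.$$
The last expression has positive derivative and increases from $-\infty$ to $1$. This gives a unique, non-degenerate minimum. Since $\mathcal E\to0$ at infinity and $\mathcal E>-1/(2r)$, we get $-\frac12<h_*<0$.

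(ii) We have $F(s_0)=-r_0^2V'(s_0)>0$ and $F'=4r^2(h_*-\mathcal E)$. This proves all but the last assertion. Next,
$$\tfrac12F=h_*r^2+r+\sum_{n\ge1}b_nr^{1-2n}.$$
So $F''(s_0)=0$ implies $4h_*r_0+1<0$. For $r\ge r_0$ it follows that $\frac12F'''<r(8h_*r+1)<0$.

(iii) Off the support and the origin, (3.1) reads $\Phi_\sigma=V-V'^2/V''$. There are three cases.

For $r>1$, the Cauchy–Schwarz inequality applied to the series gives $V'V'''>V''^2$. Hence
$$\Phi_\sigma'=V'\Big(\frac{V'V'''}{V''^2}-1\Big)<0 .$$
At $s_0$ we have $(\log F)''=0$, so $K=0$ and $h_*+\Phi_\sigma=0$ there. This proves (iii) for $1<r<r_0$.

Suppose $x$ is in the support. Then $|x-c|^{-3}$ is not $\sigma$-integrable near $x$, so the integral defining $\Phi_\sigma(x)$ is infinite for $y\ne x$. For $y=x$ it equals $\int|x-c|^{-1}d\sigma\ge\frac12$. Thus $\Phi_\sigma(x)\ge\frac12>-h_*$.

Finally suppose $x$ is in the hole of the annulus or inside the circle. By (3.2), $V-V(0)$ is a series in $r^2$ with positive coefficients, so $V'^2\le(V-V(0))V''$. Hence $\Phi_\sigma\ge V(0)\ge1$. This also holds at the origin, where $\nabla V=0$. ∎

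**Lemma 4.** *Let $r_2<r_0$. If $\mu$ is finitely supported and $(\mu,h)$ is close enough to $(\sigma,h_*)$, then $V_\mu+h>0$ and $K<0$ on $\{r\le r_2\}$, including at the centres.*

*Proof.* We claim that, off the centres, $h+\Phi_\mu$ is bounded below on this disc by a positive constant. If not, there are $(\mu_n,h_n)\to(\sigma,h_*)$ and points $x_n\to x$, with $|x|\le r_2$, such that
$$\limsup\,\big(h_n+\Phi_{\mu_n}(x_n)\big)\le0 .$$
The minimizing points $y_n$ lie in the disc of radius $R$, so we may assume $y_n\to y$. For each $A>0$, the function $|y-c|^2\min(|x-c|^{-3},A)$ is continuous in $(x,y,c)$. Therefore
$$\liminf\Phi_{\mu_n}(x_n)\ge\int|y-c|^2\min(|x-c|^{-3},A)\,d\sigma(c).$$
Letting $A\to\infty$ gives $\liminf\Phi_{\mu_n}(x_n)\ge\Phi_\sigma(x)$. This contradicts Lemma 3(iii) and proves the claim.

Off the centres, the lemma now follows from (3.1). At $c_j$ it follows by continuity, because $\Delta V/(V+h)^3\to m_j^{-2}$. ∎

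For $r>R$ we have $\partial_rV_\mu<0$, and $V_\mu\to0$ at infinity. So for $(\mu,h)$ near $(\sigma,h_*)$, the Hill region is a closed topological disc with regular boundary, and §2 applies.

## 4. The choice of the energy

We call the system $(\sigma,h_*)$ on $\{r>R\}$ the **model**. Its Jacobi metric is
$$F(s)(ds^2+d\theta^2)=d\xi^2+f(\xi)^2d\theta^2,\qquad f=\sqrt F,$$
where $\xi$ is outward arclength along rays, measured from $r=r_0$. By Lemma 3(ii),
$$f(\xi)=L_0-\tfrac13\kappa\xi^3+O(\xi^4),\qquad L_0>0,\quad\kappa>0 .$$

Let $\eta$ be the momentum conjugate to $\xi$. For $(\mu,h)$ near $(\sigma,h_*)$, orbits near the counterclockwise circular orbit can be parametrized by $\theta$. They then solve Hamilton's equations for
$$G(\xi,\eta,\theta)=-L=-\sqrt{2r^2(V_\mu+h)-f(\xi)^2\eta^2}.$$
In the model, $G=-L_0+\frac12L_0\eta^2+\frac13\kappa\xi^3$ up to terms of order four. In the variables $z=(q,p)=(\kappa L_0\xi,\kappa L_0^2\eta)$, the model equations have Hamiltonian
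$$\tfrac12p^2+\tfrac13q^3+O(|z|^4).\tag{4.1}$$

Let $\Pi=\Pi_{\mu,h}$ be the return map from $\theta=0$ to $\theta=2\pi$. It is analytic and area-preserving. Put
$$\Xi_\mu(z,h)=\big(\Pi(z)-z,\ \operatorname{tr}D\Pi(z)\big).$$
Then $\Xi_\sigma(0,h_*)=(0,2)$. We compute the derivative of $\Xi_\sigma$ at this point.

- By (4.1), $D\Pi(0)=\begin{pmatrix}1&2\pi\\0&1\end{pmatrix}$.
- The solution starting at $(q_0,0)$ equals $(q_0,0)+O(q_0^2)$ on $[0,2\pi]$. Its variational equation has matrix $\begin{pmatrix}0&1\\-2q_0&0\end{pmatrix}+O(q_0^2)$. So the trace is $2-8\pi^2q_0+O(q_0^2)$.
- We have $\partial_hG=-r^2/(f\sqrt{1-\eta^2})$, and $\partial_\xi(r^2/f)>0$ at $\xi=0$. So the $h$-derivative of the vector field at $z=0$ is $(0,b)$ with $b>0$. Thus $\partial_h\Pi=(2\pi^2b,2\pi b)$.

The derivative with respect to $(q,p,h)$ is therefore the invertible matrix
$$\begin{pmatrix}0&2\pi&2\pi^2b\\0&0&2\pi b\\-8\pi^2&*&*\end{pmatrix}.$$
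For $\mu$ near $\sigma$ and $t$ near $2$, the inverse function theorem defines
$$(z_\mu(t),h_\mu(t))=\Xi_\mu^{-1}(0,t).$$
This curve is analytic in $t$ and depends continuously on $\mu$, together with its $t$-derivatives. **We define**
$$h(\mu)=h_\mu(2).$$
At this energy there is a periodic orbit $\gamma_+$, close to the circle $r=r_0$, whose monodromy has trace $2$. The reversed orbit $\gamma_-$ has the same trace.

**Proof of Theorem 1(c).** Differentiating the fixed point equation at $t=2$ gives
$$(D\Pi-I)z_\mu'+h_\mu'\,\partial_h\Pi=0 .$$
The matrix $D\Pi-I$ has rank one. Its range is close to the $q$-axis, so it does not contain $\partial_h\Pi$. Hence $h_\mu'(2)=0$.

For $\mu=\sigma$, the curve of fixed points is the family of circular orbits, so $h_\sigma''(2)>0$ by Lemma 3(i). Thus $h_\mu''(2)>0$ for $\mu$ near $\sigma$. It follows that $h_\mu$ maps an interval $(2-\delta',2)$ diffeomorphically onto an interval $(h(\mu),h(\mu)+\delta)$.

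The corresponding fixed points are elliptic, and for almost every $t$ their rotation number is Diophantine. By Rüssmann's theorem [Rü], an elliptic fixed point of an analytic area-preserving map with Diophantine rotation number is stable. The periodic orbit then has arbitrarily small invariant neighbourhoods, so the flow is not ergodic. ∎

**Normal coordinates.** From now on $h=h(\mu)$. Let $z_+(\theta)$ represent $\gamma_+$, and let $Y(\theta)$ be the fundamental matrix along it, with $Y(0)=I$. The matrix $B=(Y(2\pi)-I)/2\pi$ satisfies $B^2=0$. So $Y(2\pi)=e^{2\pi B}$, and $Y(\theta)e^{-\theta B}$ is $2\pi$-periodic.

Let $C_0$ be the matrix with columns $Be_2$ and $e_2$. Then $C_0^{-1}BC_0=\begin{pmatrix}0&1\\0&0\end{pmatrix}$. The periodic change of variables
$$z_{\rm old}=z_+(\theta)+Y(\theta)e^{-\theta B}C_0\,z$$
has constant Jacobian and tends to the identity as $\mu\to\sigma$. In the new variables, again called $z=(q,p)$, the Hamiltonian is
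$$\tfrac12p^2+\tfrac13q^3+\mathcal R(q,p,\theta),\tag{4.2}$$
where $\mathcal R$ vanishes at $z=0$ together with its first and second $z$-derivatives. As $\mu\to\sigma$, $\mathcal R$ converges with its $z$-derivatives to the remainder in (4.1).

Consequently, given $\varepsilon>0$, there is $d\le\frac12$ such that for all $\mu$ close to $\sigma$,
$$|\partial_z^3\mathcal R|\le\varepsilon\quad\text{on }\mathcal B=\{|q|\le d,\ |p|\le d\}.\tag{4.3}$$
The same construction applies to $\gamma_-$, with $-\theta$ as time.

## 5. Passing the parabolic orbit

Put $S=\{q<0,\ p^2\le|q|^3\}$. In this section primes denote $d/d\theta$, and $v=(\delta q,\delta p)$ is a solution of the variational equation.

**Lemma 5.** *There are absolute constants $\varepsilon,C>0$ such that every system (4.2) satisfying (4.3) has the following properties.*

*(a) The only solution that stays in $\mathcal B$ for all $\theta\in\mathbb R$ is $z=0$.*

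*(b) Suppose a solution stays in $\mathcal B$ on $[\theta_0,\theta_1]$, where $\theta_0<\theta_1$, and has both endpoints in $S$. Then its transition matrix is one-signed.*

*(c) In the situation of (b), if $\delta q\,\delta p\le0$ at $\theta_1$, then*
$$\int_{\theta_0}^{\theta_1}|v|\,d\theta\le C\,|q(\theta_0)|^{-3/4}\,|v(\theta_0)| .$$

*Proof.* The first derivatives of $\mathcal R$ are $O(\varepsilon|z|^2)$, and its second derivatives are $O(\varepsilon|z|)$. All implied constants are absolute.

(a) For small $\varepsilon$,
$$(qp-p)'=p^2+(1-q)q^2+O(\varepsilon|z|^2)\ge\tfrac14|z|^2 .$$
Along a complete solution in $\mathcal B$, this gives $\int|z|^2<\infty$. Since $z$ is Lipschitz, $z\to0$ at both ends. The non-decreasing function $qp-p$ then has equal limits at $\pm\infty$, so $z\equiv0$.

(b) *Motion in $S$.* Write $y=|q|$. In $S$ we have $|z|\le2y$. The off-diagonal coefficients of the variational equation are therefore $1+O(\varepsilon)$ and $2y(1+O(\varepsilon))$. So transition matrices within $S$ have positive entries.

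Also $p'=-y^2(1+O(\varepsilon))<0$ in $S$. On the boundary $p^2=y^3$,
$$(p^2+q^3)'=pq^2(1+O(\varepsilon)).$$
A non-zero solution can thus leave $S$ only where $p>0$, and enter it only where $p<0$. After it enters, $p$ stays negative, so it cannot leave again.

Our solution therefore either stays in $S$, or consists of a piece in $S$, one *passage* outside $S$, and a second piece in $S$. The two pieces may be single points.

*The passage.* It starts at a point $(-\rho^2,\rho^3)$ with $0<\rho<1$. Put $q=\rho^2\hat q$ and $p=\rho^3\hat p$, and multiply time by $\rho$. On bounded subsets of its domain, the rescaled vector field differs by $O(\varepsilon)$ from
$$\hat q'=\hat p,\qquad\hat p'=-\hat q^2 .\tag{5.1}$$
The same holds for its first derivatives in $(\hat q,\hat p)$. These bounds are uniform in $\rho$ and in time.

The solution of (5.1) starting at $(-1,1)$ satisfies $\hat p^2+\hat q^3=\frac13(1+\hat q^3)$. It crosses $\hat q=0$, turns back, and enters $S$ transversally at $(-1,-1)$ after a finite time. Its two parts in $\hat q<0$ have transition matrices with positive entries.

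Its middle part goes from $(0,p_0)$ to $(0,-p_0)$, in a time $T(p_0)$ proportional to $p_0^{-1/3}$. The transition matrix takes the flow vector $(p_0,0)$ to $(-p_0,0)$. Differentiation in $p_0$ shows that it takes $(0,1)$ to $(p_0\,dT/dp_0,-1)$. So it equals
$$-\begin{pmatrix}1&T/3\\0&1\end{pmatrix}.$$
The product of the three matrices has negative entries.

By Gronwall's inequality and transversality, the rescaled duration, endpoint and transition matrix of the actual passage differ from these by $O(\varepsilon)$. For small $\varepsilon$, the rescaled matrix lies in a fixed compact set of one-signed matrices of determinant $1$. Undoing the scaling preserves signs. This proves (b).

(c) Let $v\ne0$ and $W=-\delta q\,\delta p$. By (b) and (2.3), $W$ strictly decreases in $S$ and across the passage. So $W>0$ on the pieces in $S$, except possibly at $\theta_1$.

Put $D=\delta p^2+2y\,\delta q^2$. In $S$,
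$$W'=-(1+O(\varepsilon))D,\qquad|y'|\le(1+O(\varepsilon))y^{3/2},\qquad D\ge2\sqrt{2y}\,W,\qquad D\ge y|v|^2 .$$
For $Z=W^{1/2}y^{-3/4}$ these give
$$\frac{Z'}Z\le-\Big(\frac12-\frac3{8\sqrt2}-O(\varepsilon)\Big)\frac DW\le-\frac D{5W}.$$
Hence
$$-Z'\ge\tfrac15\,y^{-3/4}D^{1/2}(D/W)^{1/2}\ge\tfrac15|v| .$$
The integral of $|v|$ over a piece in $S$ is thus at most $5$ times the initial value of $Z$ on that piece.

On the passage put $\hat v=(\rho^{-2}\delta q,\rho^{-3}\delta p)$. Apply (2.3) to the rescaled matrix. Since $W\ge0$ at the exit, we get $|\hat v_{\rm in}|^2\le C\rho^{-5}W_{\rm in}$. The passage lasts $O(1/\rho)$, and $|v|\le C\rho^2|\hat v_{\rm in}|$ along it. Its contribution to the integral is therefore at most
$$C\rho^{-3/2}W_{\rm in}^{1/2}=CZ_{\rm in}.$$
Across the passage, $W$ decreases and $y$ changes by a factor $1+O(\varepsilon)$, so $Z_{\rm out}\le2Z_{\rm in}$. The whole integral is at most $CZ(\theta_0)$, which proves (c). ∎

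We fix this $\varepsilon$ and a corresponding box $\mathcal B$.

## 6. Excursions

Given $r_1\in(R,r_0)$, let $U=\{r<r_1\}\subset\Sigma$ and $\bar U=\{r\le r_1\}$. The set $U$ is open and connected. An **excursion** is an orbit segment of finite positive duration with endpoints on $r=r_1$ and interior in $r>r_1$.

**Proposition 6.** *There is $r_1\in(R,r_0)$ such that, for every finitely supported $\mu$ close to $\sigma$, the following hold at energy $h(\mu)$.*

1. *$K<0$ on $\{r\le r_1\}$.*
2. *There is $t_0>0$ such that after each excursion the orbit stays in $U$ for time at least $t_0$.*
3. *Every orbit other than $\gamma_\pm$ meets $U$.*
4. *The transition matrix of each excursion, in Jacobi coordinates, is one-signed.*
5. *There is $C$ such that, if $[t_1,t_2]$ is an excursion and $Q(v(t_2))\le0$, then $\int_{t_1}^{t_2}|v(t)|\,dt\le C|v(t_1)|$.*

*Proof.* **Step 1: the model.** In the time $\tau$ defined by $dt=r^2d\tau$, with $t$ Newtonian time, the model equations are
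$$\frac{d\theta}{d\tau}=L,\qquad\Big(\frac{ds}{d\tau}\Big)^2=F(s)-L^2,\qquad\frac{d^2s}{d\tau^2}=\tfrac12F'(s),$$
and $L$ is constant. They are regular at the Hill boundary. By Lemma 3(ii), an orbit in $\{r\ge r_1\}$ with $|L|\ne L_0$ enters $\{r<r_1\}$ in both time directions. If $|L|>L_0$, it stays in $\{r<r_0\}$.

Let $|L|<L_0$. The excursion has two parts in $r_1\le r<r_0$, where $K<0$, and one part in the cap $r\ge r_0$. The cap acts by
$$(\theta,L)\mapsto(\theta+LT(L),L),$$
where $T(L)>0$ is the $\tau$-time spent in it.

Put $P(y)=F(s_0)-F(s_0+y)$, and define $A>0$ by $P(A)=L_0^2-L^2$. Then
$$T=2\int_0^A\frac{dy}{\sqrt{P(A)-P(y)}}=2\int_0^1\Big(\int_u^1\frac{P'(Aw)}{A}\,dw\Big)^{-1/2}du .$$
By Lemma 3(ii), $P'$ is convex on $y\ge0$ and $P'(0)=0$. So $P'(Aw)/A$ increases with $A$. Therefore $T$ increases with $|L|$, and $(LT)'>0$.

Let $\phi$ be the angle from the outward ray to the velocity. The circle $r=r_0$ is a geodesic, and on it $L=L_0\sin\phi$. A variation with base point on this circle therefore has Jacobi coordinates
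$$J=L_0\cos\phi\;\delta\theta,\qquad J'=\delta\phi=\frac{\delta L}{L_0\cos\phi}.$$
Between entry and exit, $\cos\phi$ is replaced by its negative. So the matrix of the cap is
$$-\begin{pmatrix}1&(L_0^2-L^2)\,(LT)'\\0&1\end{pmatrix}.$$
The other two parts have matrices with positive entries. Hence the matrix of the whole model excursion is one-signed.

**Step 2: the choice of $r_1$.** In the model, the set $\Gamma=\{r\ge r_1,\ L=L_0\}$ consists of the circular orbit and the orbits asymptotic to it. It is given by $f(\xi)\sqrt{1-\eta^2}=L_0$, that is,
$$p^2=\tfrac23|q|^3(1+O(|q|)),\qquad q_1\le q\le0,$$
where $q_1<0$ corresponds to $r_1$. Fix $r_1$ so close to $r_0$ that this curve lies in the interior of $\mathcal B$ and, apart from the origin, in the interior of $S$. Call its endpoints $(q_1,\pm p_1)$, with $p_1>0$.

Assertion 1 is Lemma 4. For $\mu$ close to $\sigma$, we still have $d^2s/d\tau^2<0$ in a fixed collar of $r=r_1$. An orbit entering $U$ must cross the inner half of this collar before it can return. This gives assertion 2.

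**Step 3: excursions close to $\Gamma$.** Consider an orbit segment in $\{r\ge r_1\}$ along which $|L-L_0|<\delta$. If $\delta$ is small and $\mu$ is close to $\sigma$, the segment lies as close to $\Gamma$ as we wish. In particular it lies in $\mathcal B$, in normal coordinates. If it is a complete orbit, it is $\gamma_+$ by Lemma 5(a).

Suppose it is an excursion, parametrized by $\theta\in[\theta_0,\theta_1]$. It starts near $(q_1,p_1)$ and ends near $(q_1,-p_1)$. By continuous dependence, we may assume that $\theta_1-\theta_0>2$. We may also assume that its first and last pieces of $\theta$-length one are as close as we wish to the corresponding pieces of orbits in $\Gamma$. These pieces lie in the interior of $S$.

In the model write $\eta=\sin\psi$, with $|\psi|<\pi/2$. The frame $(\partial_\xi,f^{-1}\partial_\theta)$ is parallel along rays. So a variation at fixed $\theta$ has
$$(J,J')=\pm\Big(\cos\psi\;\delta\xi,\ \frac{\delta\eta}{\cos\psi}\Big).$$
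Thus $(J,J')$ and $(\delta q,\delta p)$ differ, up to a common sign, by a positive diagonal matrix.

Consider the two matrices
$$A_{\rm in}:(J,J')|_{\theta_0}\mapsto(\delta q,\delta p)|_{\theta_0+1},\qquad A_{\rm out}:(\delta q,\delta p)|_{\theta_1-1}\mapsto(J,J')|_{\theta_1}.$$
They are one-signed for the pieces in $\Gamma$. Hence they are one-signed for our excursion, provided $\delta$ is small and $\mu$ is close to $\sigma$. By Lemma 5(b), the matrix over $[\theta_0+1,\theta_1-1]$ is also one-signed. This proves assertion 4 for these excursions.

If $Q\le0$ at $\theta_1$, then $\delta q\,\delta p\le0$ at $\theta_1-1$, because $A_{\rm out}$ is one-signed. Moreover $|q(\theta_0+1)|$ is bounded below, and $d\theta/dt$ lies between two positive constants. So Lemma 5(c) gives assertion 5 for these excursions.

The same argument works near $L=-L_0$. We now fix $\delta$.

**Step 4: all other orbits.** We claim that, for $\mu$ close to $\sigma$, every point with $r>r_1$ and $\big||L|-L_0\big|\ge\delta$ lies on an excursion of uniformly bounded Newtonian duration whose matrix is one-signed.

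By compactness, it suffices to consider $\mu_n\to\sigma$ and a sequence of such points converging to a point of the model. The limit has $r\ge r_1$ and $|L|\ne L_0$. Its orbit enters $\{r<r_1\}$ in both time directions. For large $n$ the perturbed orbits do the same, within a bounded time.

If the limit has $|L|>L_0$, the perturbed excursions lie in a fixed disc $\{r\le r_2\}$ with $r_2<r_0$. Their matrices have positive entries by Lemma 4. If the limit has $|L|<L_0$, its excursion meets $r=r_1$ transversally. The perturbed matrices then converge to the one-signed matrix of Step 1. This proves the claim.

Assertion 5 is immediate for excursions of bounded duration. Steps 3 and 4 cover every excursion and every complete orbit in $\{r\ge r_1\}$, so assertions 3–5 follow. ∎

## 7. Proof of Theorem 1(a) and (b)

Fix $\mu$ as in Proposition 6. Constants may now depend on $\mu$, and $x,y$ denote points of $\Sigma$. By (2.2), (2.3) and the proposition,
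$$\frac d{dt}Q(v(t))\ge c|v(t)|^2\ \text{ in }\bar U,\qquad Q\text{ does not decrease across excursions}.\tag{7.1}$$

Let $\iota:\Sigma\to\Sigma$ reverse the velocity. It preserves $U$, changes the sign of $Q$, and reverses the flow up to a smooth time change. Each estimate below for stable vectors therefore has a counterpart for unstable vectors.

### 7.1. Lyapunov exponents

Suppose $x\in\bar U$ returns to $\bar U$ at arbitrarily large times. Let $\tau_U(t)$ be the time its orbit spends in $\bar U$ during $[0,t]$. Call $v\in E_x$ **stable** if $Q(v(t))\le0$ whenever $t\ge0$ and $\varphi_tx\in\bar U$.

**Lemma 7.** *There is a non-zero stable vector at $x$. Every stable vector satisfies*
$$|v(t)|\le Ce^{-c\,\tau_U(t)}|v|\quad\text{when }t\ge0\text{ and }\varphi_tx\in\bar U,\qquad\int_0^\infty|v(t)|\,dt\le C|v|,$$
*with $C,c>0$ independent of $x$.*

*Proof.* For the times $t$ with $\varphi_tx\in\bar U$, consider the sets $\{v:|v|=1,\ Q(v(t))\le0\}$. They are compact and non-empty, and by (7.1) they are nested. Their intersection gives a stable vector.

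For stable $v$, put $W(t)=-Q(v(t))\ge0$. In $\bar U$ we have $\dot W\le-c|v(t)|^2\le-c'W$, and $W$ does not increase across excursions. Hence $W(t)\le Ce^{-c'\tau_U(t)}|v|^2$.

By Proposition 6(2), every time $t\ge t_0$ spent in $\bar U$ lies in an interval $I\subset[0,\infty)$ of length $t_0$ spent in $\bar U$. So
$$|v(t)|^2\le C\int_I|v(t')|^2dt'\le C\,W(\min I).$$
This proves the first estimate, which is trivial for $t\le t_0$.

The times in $\bar U$ therefore contribute at most $C|v|$ to the integral. The $n$-th excursion begins when $\tau_U\ge(n-1)t_0$. By Proposition 6(5) it contributes at most $Ce^{-c(n-1)t_0}|v|$. Summing over $n$ completes the proof. ∎

By Birkhoff's theorem, $\lim\tau_U(t)/t>0$ for almost every $x\in U$. Lemma 7 and Oseledets' theorem give a negative Lyapunov exponent on $E$ at almost every point of $U$. The other exponent is positive, since area on $E$ is preserved. By Proposition 6(3), the same holds almost everywhere on $\Sigma$. Pesin's entropy formula now gives positive metric entropy.

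We use the following facts about a smooth volume-preserving flow, without rest points, on a compact three-manifold, whose transverse exponents are non-zero almost everywhere [Pe, BP].

- **(P1)** Almost every $x$ has a strong stable manifold $W^s(x)$. It is an injectively immersed line, and $\varphi_tW^s(x)=W^s(\varphi_tx)$. Its tangent vectors, and the distances between its points, tend to zero in forward time. It contains a local stable curve around $x$ whose size is a positive measurable function of $x$. The same holds for $W^u(x)$ in backward time.
- **(P2)** A set of full volume has full area in the surface $\bigcup_t\varphi_tW^u(x)$ for almost every $x$. Holonomy along stable manifolds between transverse surfaces is absolutely continuous.
- **(P3)** If the flow is ergodic, it is either Bernoulli or isomorphic to the product of a Bernoulli flow and a circle rotation flow. See also [OW] and [LRS, Theorem 1.4].

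### 7.2. Stable curves have uniform size

Let $x\in U$ be typical. Let $\tilde v$ be tangent to $W^s(x)$ at a point $y\in U$, and let $v$ be its class in $E$. The orbit of $x$ returns to a compact subset of $U$ at arbitrarily large times, so the orbit of $y$ returns to $U$ as well. Since $v(t)\to0$, (7.1) shows that $v$ is stable.

Choose a smooth one-form $\vartheta$ with $\vartheta(X)=1$. Then
$$\frac d{dt}\vartheta(\tilde v(t))=d\vartheta(X,\tilde v(t))=O(|v(t)|).$$
Integrate from $t$ to $\infty$, using $\tilde v(t)\to0$ and Lemma 7. Together with $|v(t)|\le C\int_t^{t+1}|v(t')|\,dt'$, this gives
$$\sup_{t\ge0}|\tilde v(t)|\le C|v| .\tag{7.2}$$
Integrating (7.1) over a short time also gives $Q(v)\le-c|v|^2$, uniformly for $y$ in a compact subset of $U$.

Take any point of $U$ as the centre of a small closed flow box $\mathcal D\subset U$. Choose coordinates $(\alpha,\beta,t)$ with $X=\partial_t$ and with $Q=d\beta^2-d\alpha^2$ at the centre. If $\mathcal D$ is small enough, the preceding estimates give $\lambda<1$ such that, within $\mathcal D$,
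$$\begin{aligned}|d\beta|&\le\lambda|d\alpha|,&|dt|&\le C|d\alpha|&&\text{along stable curves},\\|d\alpha|&\le\lambda|d\beta|,&|dt|&\le C|d\beta|&&\text{along unstable curves}.\end{aligned}\tag{7.3}$$

We claim that, for almost every $x\in\mathcal D$, both halves of $W^s(x)$ leave $\mathcal D$. A half contained in $\mathcal D$ would be a Lipschitz graph over a bounded interval, so it would have finite length. By (7.2) and dominated convergence, the length of its image under $\varphi_t$ would tend to zero. But by (P1) and Poincaré recurrence, that image contains a half of a local stable curve of fixed size along a sequence of times tending to infinity. This contradiction proves the claim.

Thus, for almost every $x$ near the centre of $\mathcal D$, the stable curve through $x$ contains a graph over a fixed interval $|\alpha|\le\alpha_0$. Likewise the unstable curve contains a graph over a fixed interval $|\beta|\le\beta_0$.

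### 7.3. Ergodicity

Let $u$ be a bounded eigenfunction, so that $u\circ\varphi_t=e^{i\omega t}u$. We allow $\omega=0$.

There is an invariant set $\Omega$ of full measure on which this equation holds and $u$ is constant along strong stable and strong unstable curves. To see this, let $u_0$ be continuous. The forward and backward time averages of $e^{-i\omega t}u_0\circ\varphi_t$ both converge almost everywhere to the projection of $u_0$ on the eigenspace. The forward limit is constant along stable curves, and the backward limit along unstable curves. Finally, $u$ is an almost-everywhere limit of such projections.

Take typical points $x,x'$ near the centre of $\mathcal D$, at distance $\varrho>0$. Flowing their unstable curves gives two surfaces in $\mathcal D$. On each of them $\alpha$ is a $\lambda$-Lipschitz function of $\beta$.

Consider points $y$ of the first surface within distance $\varrho$ of $x$. By §7.2, (P2) and (7.3), the stable curve through almost every such $y$ meets the second surface transversally, at a point $y'$ within distance $C\varrho$ of $x$. By (P2) we can choose $y$ so that $y,y'\in\Omega$. Then
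$$u(y)=u(y'),\qquad u(y)=e^{i\omega t}u(x),\qquad u(y')=e^{i\omega t'}u(x'),$$
where $|t|,|t'|\le C\varrho$ by (7.3). Therefore
$$|u(x)-u(x')|\le C\,|\omega|\,\|u\|_\infty\operatorname{dist}(x,x').\tag{7.4}$$

For $\omega=0$, this says that $u$ is locally constant almost everywhere on $U$. The set $U$ is connected, and almost every orbit meets it. So $u$ is constant almost everywhere, and **the flow is ergodic.**

### 7.4. The Bernoulli property

By (P3), it remains to exclude an eigenfunction with $\omega\ne0$ and $|u|=1$. By (7.4), such a function has a continuous version on $U$. Using the flow and Proposition 6(3), we extend it to a continuous function on
$$\Sigma'=\Sigma\setminus(\gamma_+\cup\gamma_-).$$
By continuity, $|u|=1$ and the eigenfunction equation hold everywhere on $\Sigma'$.

The projection of $\gamma_+$ is a simple closed geodesic. It bounds a closed disc $\mathbb D$ that contains all the centres in its interior. There are at least two centres when $\mu$ is close to $\sigma$.

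Among all paths in $\mathbb D$ joining two distinct centres, take one of least Jacobi length. By minimality its interior contains no centre. Since $\partial\mathbb D$ is a geodesic, $\mathbb D$ is locally convex, so the path is a geodesic. It cannot touch $\partial\mathbb D$, because it would then be tangent to that geodesic and coincide with it. Reflection at its two ends gives a periodic orbit $\gamma_0$ lying over the interior of $\mathbb D$.

Let $T>0$ be the period of $\gamma_0$. The loop $u\circ\gamma_0$ has degree $\omega T/2\pi$. The loop $\iota\circ\gamma_0$ runs through the same orbit backwards, so $u\circ\iota\circ\gamma_0$ has degree $-\omega T/2\pi$.

On the other hand, rotating all velocities through angles from $0$ to $\pi$ is a homotopy from $\gamma_0$ to $\iota\circ\gamma_0$. It is well defined at collisions, where it rotates $\zeta$. It stays over the interior of $\mathbb D$, hence in $\Sigma'$. The two degrees are therefore equal, which forces $\omega=0$.

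Thus $\varphi$ is Bernoulli, and by §2 so is the Newtonian flow. This proves Theorem 1(a).

### 7.5. A dense collision orbit

The collision circle $\{w=0\}$ at a centre has tangent vectors with $J=0$ and $J'\ne0$. By (7.1), its image after a short positive time is a curve in $U$ on whose tangents $Q>0$.

Centre the box $\mathcal D$ at a point of this curve. Near the centre, the flow-out of the curve is a surface on which $|d\alpha|\le|d\beta|$. By §7.2, this surface meets the stable curve of almost every nearby point. By ergodicity, almost every such point has a forward orbit accumulating on all of $\Sigma$. Hence some orbit ejected from a centre is asymptotic to such an orbit, and is itself dense. Reversing time gives a dense orbit ending in a collision. This proves Theorem 1(b). ∎
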